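\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\sC}{\mathsf C}
\newcommand{\sh}{\mathsf h}
\newcommand{\sm}{\mathsf m}
\newcommand{\st}{\mathsf t}
\newcommand{\bE}{\mathbf E}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\ts}{\tau^{\mathrm{step}}}

\title[The Pokrovsky--Talapov law for the Ising crystal]{The Pokrovsky--Talapov law for the three-dimensional Ising crystal}
\author{Claude}
\date{Autonomous unpublished manuscript}

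\begin{document}

\begin{abstract}
For the nearest-neighbour Ising model on $\Z^3$ at low temperature, we determine the surface tension of a slightly tilted interface up to third order in the slope. The correction to the step free energy is cubic, with the coefficient predicted by the free-fermion picture of steps. It follows that the Wulff crystal departs from its facets with exponent $3/2$.
\end{abstract}

\maketitle

\section{Introduction and results}

At low temperature, the equilibrium crystal of the three-dimensional Ising model has flat facets. The way facets join the rounded part of a crystal was predicted long ago by Gruber and Mullins~\cite{GM} and, in the related setting of incommensurate phases, by Pokrovsky and Talapov~\cite{PT}. A slightly tilted interface should look like a dilute gas of steps. At density $\rho$, keeping the steps from crossing should cost an entropy of order $\rho^3$ per unit area, so that the crystal recedes like $r^{3/2}$ at distance $r$ from a facet. Treating the steps as free fermions also predicts a universal relation between the amplitude and the curvature of the facet boundary~\cite{JST,AAY}.

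For a long time, proofs were limited to exactly solvable models, such as the zero-temperature corner of the Ising crystal~\cite{CK,FS} and dimer models~\cite{KOS}. Giuliani, Mastropietro, Renzi and Toninelli~\cite{GMRT} recently went beyond solvability. They proved the law for a weakly interacting dimer model, using a fermionic renormalization group.

For the Ising model at positive temperature, Dobrushin~\cite{Dob} proved that horizontal interfaces are rigid. Bricmont, El Mellouki and Fr\"ohlich~\cite{BEF} showed that the linear term in the cost of a tilt is at least the step free energy, and Miracle-Sol\'e~\cite{MS} identified the two at low temperature. Gaussian free field fluctuations of Ising interfaces are the subject of the recent work~\cite{LL}. We are not aware of any result on the term that follows the linear one.

The obstacle is that steps interact, through the bulk and through the small excitations of the interface, and this interaction may be attractive. Its competition with entropic repulsion is delicate already for one contour near a wall~\cite{IST}. For the solid-on-solid model, Caputo, Martinelli and Toninelli~\cite{CMT} showed by monotonicity that $k$ steps cost at least $k$ times as much as one. Such a bound discards the repulsion together with the attraction, and so it misses the cubic term. In their study of a planar Potts interface along a wall, Ioffe, Ott, Velenik and Wachtel~\cite[Lemma~3.1]{IOVW} used monotonicity in a way that keeps the repulsion. They bounded the constrained partition function by the expectation of a penalty under the \emph{free} measure, and estimated this expectation with the effective random walk.

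Here we apply that idea to a positive density of steps, and obtain the Pokrovsky--Talapov law for the Ising crystal, with its amplitude, at all sufficiently low temperatures and along the whole boundary of a facet. The counterpart of their lemma is Proposition~\ref{prop:penalty}. It bounds the partition function of many Ising steps by that of \emph{independent} steps which pay a penalty when they are out of order. The interaction between steps is never estimated.

\subsection{Notations and Conventions}

We write $K$ for absolute constants, and $\delta,\kappa$ for functions of $\beta$ alone such that $\delta\to0$ and $\kappa\to\infty$ as $\beta\to\infty$. The positive constants $C,c$ may depend on $\beta$ and on auxiliary parameters that are kept fixed, but not on the slope or on the box. All these symbols may change value from one occurrence to the next, unless they carry an index.

Spins sit on the unit cubes of $\Z^3$. \emph{Plaquettes} are the closed faces of these cubes, and two sets \emph{touch} if they intersect. Points of the horizontal plane are written $y=(x,t)$. A \emph{column} is the stack of cubes above a unit square, and is identified with the centre of that square. \emph{Row} $t$ consists of the columns between the lines $t$ and $t+1$. \emph{Layer} $j$ consists of the cubes between heights $j-1$ and $j$.

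\subsection{The Ising Model}

For a finite set of cubes $\Lambda$ and a spin configuration $\xi$, let
\[
Z_\Lambda(\xi)=\sum_{\sigma=\xi\text{ off }\Lambda}e^{-\beta|\partial\sigma|},
\]
where $\partial\sigma$ is the set of faces of cubes of $\Lambda$ that separate opposite spins. Let $\mu^\xi_\Lambda$ be the associated Gibbs measure. If $R$ is a lattice rectangle and $\xi$ is $+$ far below and $-$ far above in each column, we set
\[
\cZ_R(\xi)=\lim_{N\to\infty}\frac{Z_{R\times[-N,N]}(\xi)}{Z_{R\times[-N,N]}(+)} .
\]
The ratio is eventually nondecreasing by Lemma~\ref{lem:volume}, and is bounded for large $\beta$ by the Peierls estimate. The limiting measures are denoted $\mu^\xi_R$. An integer-valued \emph{height function} $b$ on the columns is identified with the configuration that is $+$ exactly in the layers $j\le b$.

\subsection{Surface Tension, Step Free Energy and Wulff Shape}

For $u\in\R^2$, the surface tension per unit of projected area is
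\[
f(u)=-\lim_{n\to\infty}\frac1{n^2}\log\cZ_{[0,n]^2}\bigl(\lfloor u\cdot y\rfloor\bigr).
\]
This limit exists and is convex in $u$~\cite{MMR}. The upper boundary of the Wulff crystal is the graph of
\[
z(y)=\inf_u\{f(u)-u\cdot y\}.
\]
The free energy of one step with direction $(s,1)$ is
\begin{equation}\label{eq:t}
\st(s)=-\lim_{T\to\infty}\frac1T\log\frac{\cZ_{R_T}(\one_{\{x>st\}})}{\cZ_{R_T}(0)},\qquad R_T=[-T^3,T^3]\times[0,T].
\end{equation}
Put $\ts(\rho,-s\rho)=\rho\,\st(s)$ for $\rho\ge0$ and $|s|\le1$, and extend $\ts$ to $\R^2$ by the lattice symmetries. Let $\cF=\{y: u\cdot y\le\ts(u)\text{ for all }u\}$. We shall see that, for large $\beta$, the curve $\partial\cF$ is analytic and has positive curvature. Let $\chi(\mathbf e)$ be its curvature at the point with outer normal $\mathbf e$. For $u=\rho(1,-s)$, a direct computation gives
\begin{equation}\label{eq:curv}
\chi(u/|u|)\,|u|^3=\rho^3/\st''(s).
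\end{equation}

\subsection{Results}

\begin{theorem}\label{thm:main}
There exists $\beta_0$ such that, for every $\beta\ge\beta_0$,
\[
f(u)=f(0)+\ts(u)+\frac{\pi^2}{6}\,\chi(u/|u|)\,|u|^3+o(|u|^3)
\]
as $u\to0$, uniformly in the direction of $u$.
\end{theorem}

\begin{corollary}\label{cor:shape}
For $\beta\ge\beta_0$, the top facet of the Wulff crystal is $\cF\times\{f(0)\}$. If $y_0\in\partial\cF$ has outer normal $\mathbf e$, then, as $r\downarrow0$,
\[
z(y_0+r\mathbf e)=f(0)-\frac{2\sqrt2}{3\pi\sqrt{\chi(\mathbf e)}}\;r^{3/2}\,(1+o(1)).
\]
\end{corollary}

The law is expected to hold at all temperatures below the roughening temperature. We only treat large $\beta$, because our description of a single step relies on cluster expansions.

\subsection{Organization of the Paper}

Section~\ref{sec:step} represents one step as a random walk and controls the spins around it. Section~\ref{sec:rep} compares a bundle of steps with independent penalized steps. The results are proved in Section~\ref{sec:proof}, using estimates on a fixed number of random walks that are established in Section~\ref{sec:rw}. Appendix~\ref{app} bounds $f$ from below in terms of a finite box. From now on, $\beta$ is large.

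\section{Wall Decomposition and Ornstein--Zernike Theory for a Step}\label{sec:step}

\subsection{Aggregates and Skeletons}

The material in this subsection is Dobrushin's wall decomposition~\cite{Dob}, with clusters attached to the walls as in~\cite{HKZ,MS}. We arrange it so that all weights are nonnegative.

Fix a rectangle $R$ and a height function $b$. The vertices of $\partial R$ at which the boundary value of $b$ changes are called \emph{jumps}. The boundary of $\partial\sigma$ modulo $2$ is a closed curve on the side of the cylinder $R\times\R$, determined by $b$. The connected component of $\partial\sigma$ containing this curve is the \emph{interface} $I$. The other components are closed surfaces, called \emph{bubbles}. Let $\sigma_I$ be the configuration with $\partial\sigma_I=I$. Writing $\sigma=\sigma_I\sigma'$, we get
\begin{equation}\label{eq:int}
\cZ_R(b)=\sum_Ie^{-\beta|I|}\,\mu^+_R(\sigma'=+\text{ on the cubes touching }I).
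\end{equation}
Given $I$, the law of $\sigma'$ is $\mu_R^+$ conditioned on the event in~\eqref{eq:int}.

We use the cluster expansion~\cite{KP} in the following form. Consider a gas of polymers with pairwise disjoint connected supports. Assume that a polymer of size $n$ has a support of size at most $Kn$ and activity at most $e^{-\kappa n}$, and that at most $K^n$ such polymers contain a given point. Then the logarithm of the partition function of the polymers avoiding a set $S$ is $\sum_{\sC\cap S=\varnothing}\Phi(\sC)$. Here the \emph{clusters} $\sC$ are connected sets, $|\Phi(\sC)|\le e^{-\kappa|\sC|}$, and $\Phi(\sC)$ depends only on the activities of the polymers supported in $\sC$.

Apply this to the bubbles. Let $\kappa_1$ be the resulting value of $\kappa$, and put $\Phi(\sC)=0$ if $\sC$ leaves the cylinder. Let $n(\sC,I)$ be the number of plaquettes of $I$ touching $\sC$, and let $\delta_1$ be the sum of $e^{-\kappa_1|\sC|}$ over the connected sets of plaquettes touching a given plaquette. Following a device used in~\cite{IST}, we write the probability in~\eqref{eq:int} as
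\begin{equation}\label{eq:pos}
\exp\Bigl(-\sum_{\sC\cap I\ne\varnothing}\Phi(\sC)\Bigr)=e^{-\delta_1|I|}\sum_{\mathcal C}\prod_{\sC\in\mathcal C}\Psi(\sC,I),
\end{equation}
where $\mathcal C$ runs over finite families of clusters touching $I$, and
\[
\Psi(\sC,I)=\exp\bigl(e^{-\kappa_1|\sC|}n(\sC,I)-\Phi(\sC)\bigr)-1\in[0,e^{-\kappa|\sC|}].
\]

The \emph{shadow} of a set is its image under the map that sends a point to the point of $R$ nearest to its horizontal projection. The \emph{support} of $(I,\mathcal C)$ is the union of the shadows of the vertical plaquettes of $I$, of the columns containing several horizontal plaquettes of $I$, and of the clusters of $\mathcal C$. An \emph{aggregate} $A$ is the part of $(I,\mathcal C)$ lying over one component of the support. It is \emph{open} if this component contains a jump, and \emph{closed} otherwise. Its \emph{excess} is the number of its plaquettes, not counting one horizontal plaquette per column. Its size $\|A\|$ is its excess plus the total size of its clusters. Its activity is
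\[
\mathsf z(A)=e^{-(\beta+\delta_1)\,\mathrm{excess}(A)}\prod_{\sC\in A}\Psi(\sC,I)\le e^{-\kappa\|A\|}.
\]

Each component of the complement of the support is covered by one flat sheet of $I$. If $S$ is a component of the support, then each component of $R\setminus S$ contains exactly one of these flat regions that borders $S$, and the border is connected. Moreover, boundary points with different values of $b$ are separated by open aggregates. A closed aggregate can therefore be erased, or inserted in a flat region, by shifting vertically what it encloses. Consequently, $(I,\mathcal C)$ is in bijection with the data of its open aggregates and of an arbitrary family of closed aggregates, taken up to vertical translation, all supports being disjoint. Its weight is $e^{-(\beta+\delta_1)|R|}\prod_A\mathsf z(A)$.

The plaquettes of $I$ that meet the vertical lines over the support of $A$ form, together with the clusters of $A$, a connected set of at most $K\|A\|$ plaquettes. Indeed, a path through a flat sheet can be rerouted along its border. So at most $K^n$ closed aggregates of size $n$ contain a given vertex in their support, and the cluster expansion applies to the gas of closed aggregates. This gives
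\begin{equation}\label{eq:flat}
\log\cZ_R(0)=-f(0)|R|+O(|\partial R|).
\end{equation}

Finally, we sum over the closed aggregates and use~\eqref{eq:pos} a second time. Now $I$ is replaced by the set of vertices in the supports of the open aggregates, and the clusters are connected sets of vertices of $\Z^2$. The open aggregates together with these \emph{planar clusters} form the \emph{skeleton} $\Gamma$, whose size $\|\Gamma\|$ is the sum of their sizes. We obtain
\begin{equation}\label{eq:skel}
\frac{\cZ_R(b)}{\cZ_R(0)}=\sum_\Gamma W_R(\Gamma),\qquad 0\le W_R(\Gamma)\le e^{-\kappa\|\Gamma\|}.
\end{equation}
The weight $W_R$ is a product of one factor per excess plaquette, per vertex of the support and per cluster. The factors of objects that do not reach $\partial R$ are translation invariant and independent of $R$. If there are $J$ jumps, then there are at most $K^{n+J}$ skeletons of size $n$. Let $I_\Gamma$ be the interface of $\Gamma$ without closed aggregates, and let $\sigma_\Gamma$ be its configuration.

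All weights being nonnegative, we can sample $\mu_R^b$ in three stages: first $\Gamma$, with law proportional to $W_R$; then the hard-core gas of closed aggregates avoiding the open ones; and then the bubbles, given $I$.

\subsection{Irreducible Pieces and the Effective Random Walk}

Let $R=[x_-,x_+]\times[0,T]$. Assume that $b$ is $0$ on the left and $1$ on the right, with just two jumps, $(a,0)$ and $(a',T)$. The skeleton is then called a \emph{step}.

A row is a \emph{cut} if its mid-line meets the shadow of exactly one vertical plaquette of $I_\Gamma$, and meets no planar cluster and no shadow of a cluster. The cross-section of $I_\Gamma$ in such a row is a perfect step. The cuts split $\Gamma$ into \emph{irreducible pieces}, and $W_R$ factorizes over them. We attach to each piece the vertical plaquette of the cut that follows it, and add a fictitious one to the last piece. A piece $\gamma$ has a size $\|\gamma\|$, a duration $\theta\ge1$, which is the number of lines $t\in\Z$ it occupies, and a displacement $\zeta$ in the $x$-direction. Pieces that do not reach $\partial R$ have translation-invariant weights $W(\gamma)$, and any such pieces can be concatenated.

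\begin{proposition}\label{prop:OZ}
For $|s|\le5/4$, there are $\lambda,\nu$, analytic in $s$, such that $\mathbf p(\gamma)=W(\gamma)e^{\lambda\zeta+\nu\theta}$ is a probability measure on irreducible pieces with
\[
\bE\zeta=s\,\bE\theta,\qquad \bE e^{c\|\gamma\|}\le C .
\]
The same exponential bound holds for the tilted weights of first and last pieces. The limit~\eqref{eq:t} equals $\lambda s+\nu$, and
\[
D(s):=\frac{\bE(\zeta-s\theta)^2}{\bE\theta}=\frac1{\st''(s)}>0 .
\]
\end{proposition}

\begin{proof}
Consider a piece $\gamma$, irreducible or not, and possibly reaching $\partial R$. The section of its interface in layer $1$ contains a self-avoiding path $\pi$ from the entry to the exit, so that the ribbon $\pi\times[0,1]$ lies in the interface. Choose $\pi$ by a fixed rule. Let $d$ be the number of its edges that go backward in $t$, and let $q=\|\gamma\|-|\pi|$.

Call a vertex exceptional if it lies in the shadow of a vertical plaquette off the ribbon, of a column with several horizontal plaquettes, or of a three-dimensional cluster. Over any other vertex of the support, the interface consists of the ribbon and of horizontal plaquettes adjacent to it. There are at most $Kq$ plaquettes over exceptional vertices. Together with the three-dimensional clusters, they form connected sets, each within distance $2$ of the ribbon. These sets, the planar clusters and $\pi$ determine $\gamma$. The weight of $\gamma$ is at most $e^{-\beta|\pi|-\kappa q}$. Summing over the attached sets, with a smaller $\kappa$,
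\[
\sum_{\gamma:\,\pi(\gamma)=\pi}W_R(\gamma)e^{\kappa q}\le e^{-(\beta-\delta)|\pi|}.
\]

Let $\lambda\ge0$ satisfy $r:=e^{\lambda-\beta}\le3/5$, and let $e^{\nu-\beta}\le2$. The path $\pi$ has $\theta+2d$ edges in the $t$-direction, separated by straight runs. After tilting and multiplying by $e^{|\pi|/10}$, the sum over one run consists of two geometric series of ratio at most $3/4$. Hence
\begin{equation}\label{eq:gap}
\sum_{\gamma\text{ of duration }\theta}W_R(\gamma)\,e^{\lambda\zeta+\nu\theta}\,e^{\|\gamma\|/10}\,e^{\kappa(d+q)}\le K^\theta .
\end{equation}
In an irreducible piece no inner row is a cut, so $d+q\ge\theta-1$. By~\eqref{eq:gap}, the irreducible pieces with $d+q\ge1$ have total tilted weight at most $\delta$, even with the factor $e^{\|\gamma\|/10}$. The other ones are the bare runs of duration one, whose total tilted weight is $e^{\nu-\beta}(1-r)^{-1}(1+O(\delta))$.

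The equation $\sum_\gamma W(\gamma)e^{\lambda\zeta+\nu\theta}=1$ thus has a unique solution $\nu(\lambda)$, which is analytic, and the exponential bounds follow. Differentiating gives $\nu'=-\bE\zeta/\bE\theta=:-s$ and $\nu''=-D<0$. By symmetry, $s=0$ at $\lambda=0$, while $s=3/2+O(\delta)$ at $r=3/5$. Negative $s$ are obtained by reflection.

It remains to identify the limit. The steps in~\eqref{eq:t} have total weight $e^{-(\lambda s+\nu)T+O(1)}$ times their tilted mass. This mass is bounded by the description of $\bQ$ below. It is at least $e^{-o(T)}$, by the law of large numbers, if one adjusts the two ends with bare runs. So $\st=\lambda s+\nu$, whence $\st'=\lambda$ and $\st''=1/D$.
\end{proof}

Let $\bQ$ be the measure on steps that start at $(a,0)$ and have a free endpoint,
\[
\bQ(\Gamma)=W_R(\Gamma)e^{\lambda(a'-a)+\nu(T+1)} .
\]
We always take $a$ at distance at least $T^2$ from $x_\pm$. By~\eqref{eq:gap}, $\bQ[e^{\|\Gamma\|/10}]\le K^{T+1}$. So the steps that reach a lateral side have mass at most $Ce^{-cT^2}$, even with an extra factor $e^{c\|\Gamma\|}$. Steps without cuts have mass at most $Ce^{-cT}$, with the same extra factor. Apart from these, $\bQ$ is dominated by a first piece, a sequence of independent pieces with law $\mathbf p$, and a last piece, the durations adding up to $T+1$. In particular, $\bQ[1]\le C$.

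We write $X(t)$ for the abscissa at which the step enters the piece containing the line $t$, and $Y(t)=X(t)-st$.

\subsection{The Spins Given the Skeleton}

Let $\sm_v=\mu_R^+(\sigma_v)\in[1-\delta,1]$. It depends only on the column of the cube $v$.

\begin{lemma}\label{lem:conc}
Let $\sh$ be a finitely supported function on the cubes above $R$, such that $\sum_{v\text{ in row }t}|\sh_v|\le1$ for every $t$. Then, for all $b$ and $\Gamma$,
\[
\log\mu_R^b\Bigl(e^{\sum_v\sh_v(\sigma_v-\sm_v\sigma_{\Gamma,v})}\Bigm|\Gamma\Bigr)\le K\sum_v\sh_v^2+\delta\sum_v|\sh_v|\,e^{-\sqrt{d(v,I_\Gamma)}} .
\]
\end{lemma}

\begin{proof}
First condition on $I$, and add the magnetic field $r\sh$ with $r\in[0,1]$. The interior of a bubble of area $n$ meets at most $n/4$ rows, so flipping it changes the field term by at most $n$. Hence any given external bubbles are all present with probability at most the product of the factors $e^{-(\beta-1)n}$.

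We now use disagreement paths, as in~\cite{vdB}. The covariance of $\sigma_v$ and $\sigma_{v'}$ is at most, in absolute value, twice the probability that $v$ and $v'$ are joined by a path of cubes on which two independent copies disagree. Such a path is covered by a chain of interiors of external bubbles of the two copies. Summing over chains bounds the covariance by $\delta e^{-|v-v'|}$. Applied to one conditioned and one unconditioned copy of $\mu_R^+$, the same argument gives $|\mu_R^b(\sigma_v\,|\,I)-\sm_v\sigma_{I,v}|\le\delta e^{-d(v,I)}$.

Let $\Theta$ be the set where $\sigma_I\ne\sigma_\Gamma$. Every plaquette of $I\setminus I_\Gamma$ borders $\Theta$. By Taylor's formula in $r$, the logarithm of the expectation given $I$ is therefore at most
\[
K\sum_v\sh_v^2+\delta\sum_v|\sh_v|e^{-d(v,I_\Gamma)}+\sum_{v\in\Theta}\tilde\sh_v,\qquad \tilde\sh_v=K\sum_{v'}|\sh_{v'}|e^{-|v-v'|}.
\]

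Call hull of a closed aggregate its support with the holes filled in. If $v\in\Theta$, then the column of $v$ lies in the hull of some closed aggregate. Let $A$ be the largest one. Since supports are disjoint, there are at most $K\|A\|$ such aggregates, and each changes heights by at most $\|A\|$. So $v$ belongs to the set $\Theta_A$ of cubes over the hull of $A$ that are within distance $K\|A\|^2$ of $I_\Gamma$.

Put $\varphi(A)=\sum_{v\in\Theta_A}\tilde\sh_v$. The hull meets at most $K\|A\|$ rows, so $\varphi(A)\le K\|A\|$. In a hard-core gas, given polymers are all present with probability at most the product of their activities. Hence
\begin{align*}
\log\mu_R^b\bigl(e^{\sum_{A\text{ present}}\varphi(A)}\bigm|\Gamma\bigr)&\le\sum_A\mathsf z(A)\bigl(e^{\varphi(A)}-1\bigr)\\
&\le\sum_v\tilde\sh_v\sum_{A:\,v\in\Theta_A}\mathsf z(A)e^{K\|A\|}\le\delta\sum_v\tilde\sh_v\,e^{-\sqrt{d(v,I_\Gamma)}} .
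\end{align*}
The claim follows, because the square root is subadditive.
\end{proof}

\section{Entropic Repulsion}\label{sec:rep}

\subsection{Sorting Boundary Conditions}

The next inequality comes from the duplicated variables of Lebowitz~\cite{Leb}. For $F\equiv1$, it is the type of bound used in~\cite{BEF,CMT}. The function $F$ is what will carry the repulsion.

\begin{lemma}\label{lem:sort}
Let $\xi_1,\dots,\xi_N$ be boundary conditions, and let $\xi_1^*\ge\dots\ge\xi_N^*$ be obtained by sorting their values at each cube. Let $F\ge0$ be a function of finitely many of the sums $\Sigma_v=\sigma^1_v+\dots+\sigma^N_v$. Then
\[
\prod_i\cZ_R(\xi_i)\cdot\Bigl(\bigotimes_i\mu_R^{\xi_i}\Bigr)(F)\le\prod_i\cZ_R(\xi_i^*)\cdot\Bigl(\bigotimes_i\mu_R^{\xi_i^*}\Bigr)(F).
\]
\end{lemma}

\begin{proof}
Sorting can be done by successive pairwise comparisons, so we may take $N=2$. We may also work in finite volume. Fix $\Sigma$. The total energy of a pair of neighbours $v,v'$ depends only on $\Sigma$, unless $\Sigma_v=\Sigma_{v'}=0$, in which case it equals $2\cdot\one_{\{\sigma^1_v\ne\sigma^1_{v'}\}}$. The remaining sum is thus the partition function of an Ising ferromagnet on $\{\Sigma=0\}$. Its boundary spins are given by $\xi_1$ on the left-hand side, and are all $+$ on the right-hand side. By the high-temperature expansion, the second partition function is at least the first.
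\end{proof}

\subsection{Bundles of Steps}

Fix an integer $M\ge3$ and $\epsilon\in(0,1/10)$. Let $|s|\le5/4$, let the spacing $w=1/\rho$ be large, and set
\[
T=\lceil w^{13/4}\rceil,\qquad k=M\lceil w^{3/2}/M\rceil,\qquad m=\lceil w^{3/4}\rceil,\qquad \ell=\lceil\epsilon w\rceil .
\]
A \emph{bundle} is a boundary condition obtained by truncating $\lfloor(x-st-x_0)/w\rfloor$ to the interval $[0,k]$. We translate so that $x_0\in[0,1)$. We consider a bundle $b$ in $R=[x_-,x_+]\times[0,T]$, with all jumps at distance at least $T^2$ from the lateral sides.

Sorting the $k$ boundary conditions $b,1,2,\dots,k-1$ produces $b_1,\dots,b_k$, where $b_j$ is the truncation of $b$ to $[j-1,j]$. Each $b_j$ forces a single step, in layer $j$, from $x=jw+O(1)$ to $x=jw+sT+O(1)$. We now choose $F$ so that it records the fact that the interface forced by $b$ has few overhangs.

A \emph{period} is a set of rows $t\in[im,(i+1)m)\subset[0,T)$. A \emph{block} $B$ consists of the columns of one period with
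\[
x-st\in[i'\ell,(i'+1)\ell)\subset[-2\epsilon kw,(1+2\epsilon)kw],
\]
for some integer $i'$. Thus $|B|=\ell m$. Let $B_j$ be the set of cubes of layer $j$ over $B$. For $1\le j\le k$, put
\[
n_j(B)=\frac12+\frac1{2|B|}\sum_{v\in B_j}\bigl(\Sigma_v-(k-2j+1)\sm_v\bigr).
\]
The number $k-2j+1$ is the sum of the spins in layer $j$ of the flat configurations $1,\dots,k-1$. It is also the corresponding sum for the configurations $b_i$, $i\ne j$. So $n_j(B)$ estimates the density of $+$ spins in layer $j$ of the first copy before sorting, and of the $j$th step after sorting.

Let $\cE$ be the event that there exist numbers $\bar n_j(B)$ with
\begin{equation}\label{eq:E}
\max_{j,B}|n_j(B)-\bar n_j(B)|\le\frac18,\qquad \sum_{j,B}\bigl(\bar n_{j+1}(B)-\bar n_j(B)\bigr)_+\le\frac{C_1kT}{\ell m}.
\end{equation}

\begin{lemma}\label{lem:E}
For a suitable $C_1$ and large $w$, the event $\cE$ has probability at least $1/2$ under $\mu_R^b\otimes\mu_R^1\otimes\dots\otimes\mu_R^{k-1}$.
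\end{lemma}

\begin{proof}
Let $\Gamma$ be the skeleton of the first copy. Keeping only the bare level lines of $b$ in~\eqref{eq:skel} gives $\cZ_R(b)/\cZ_R(0)\ge e^{-CkT}$. The skeletons of size $n$ have total weight at most $K^ke^{-n}$. So $\|\Gamma\|\le C_1kT$ with probability at least $3/4$.

Let $\bar n_j(B)$ be the density of $+$ spins of $\sigma_\Gamma$ in $B_j$. A horizontal plaquette with $-$ below and $+$ above contributes to the excess. Therefore the sum in~\eqref{eq:E} is at most $\|\Gamma\|/(\ell m)$.

Now apply Lemma~\ref{lem:conc} to all $k$ copies, with $\sh=\pm(c_1/k)\one_{B_j}$. The right-hand sides add up to at most $K(c_1+\delta)c_1|B|/k$. This is at most $c_1|B|/(16k)$ if $c_1$ is a small absolute constant. By Markov's inequality, $|n_j(B)-\bar n_j(B)|>1/8$ has probability at most $2e^{-c_1|B|/(16k)}\le 2e^{-cw^{1/4}}$. There are only polynomially many pairs $(j,B)$.
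\end{proof}

\subsection{The Penalty}

Consider $k$ steps $\Gamma_1,\dots,\Gamma_k$, with positions $Y_1,\dots,Y_k$. A piece is \emph{large} if its size exceeds $w^{1/8}$. Let $\Delta$ be the total size of the large pieces of all steps. Step $j$ is \emph{confined} if $Y_j(t)\in[-\epsilon kw,(1+\epsilon)kw]$ for all $t$.

An index $j<k$ is \emph{active} in a period if step $j$ is confined and no large piece of step $j$ or $j+1$ meets the period. In that case, $Y_j$ and $Y_{j+1}$ vary by at most $Kw^{7/8}<\ell$ during the period. Let $y_j,y_{j+1}$ be their values at its beginning.

We define a set $\cD$ of \emph{defects}. These are triples $(B,j,j')$ with $j<j'$, such that $B$ is to the left of $X_j$ and to the right of $X_{j'}$ in every row of its period. In each period, we proceed as follows.
\begin{enumerate}
\item If $j$ is active and $y_j-y_{j+1}\ge4\ell$, choose a block $B$ whose range of $x-st$ lies in $[y_j-3\ell,y_j-\ell]$. Put $(B,j,j+1)$ in $\cD$.
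\item An active $j$ \emph{claims} all blocks whose range lies in
\[
[\,y_j+\ell,\ y_j+\min(y_{j+1}-y_j,2Mw)-\ell\,].
\]
If $j<j'$ are consecutive claimants of the same block $B$, then $B$ is to the left of $X_{j+1}$ and to the right of $X_{j'}$. Hence $j'>j+1$, and we put $(B,j+1,j')$ in $\cD$.
\end{enumerate}
The two kinds of defects are counted separately. The first kind detects steps in the wrong order. The second kind detects space that is used twice.

\begin{proposition}\label{prop:penalty}
For large $w$,
\[
\frac{\cZ_R(b)}{\cZ_R(0)}\le e^{-kT\st(s)+Ck}\;\bQ^{\otimes k}\Bigl[\,1\wedge\exp\Bigl(-\frac{c\,m}{k}\,|\cD|+C\Delta+CTw^{-1/2}\Bigr)\Bigr],
\]
where the $j$th step starts at the first jump of $b_j$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:sort} and~\ref{lem:E}, and by~\eqref{eq:skel},
\[
\frac{\cZ_R(b)}{\cZ_R(0)}\le2\sum_{\Gamma_1,\dots,\Gamma_k}\prod_jW_R(\Gamma_j)\cdot\mathbb P(\cE\,|\,\Gamma_1,\dots,\Gamma_k),\qquad\mathbb P=\bigotimes_j\mu_R^{b_j}.
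\]
For these steps, $W_R(\Gamma_j)=e^{-T\st(s)+O(1)}\bQ(\Gamma_j)$. It remains to bound the conditional probability of $\cE$.

Let $\bar\sigma^i$ be the configuration with height $i-1$ to the left of $X_i$ and height $i$ to its right. Set
\[
\sh=h_0\sum_{(B,j,j')\in\cD}(\one_{B_j}-\one_{B_{j'}}),\qquad S=\sum_v\sh_v\Bigl(\Sigma_v-\sm_v\sum_i\bar\sigma^i_v\Bigr).
\]
In a given period, each layer takes part in at most $C$ defects. So, with $h_0=c_2/(kw)$ and $c_2$ small, $\sh$ satisfies the assumption of Lemma~\ref{lem:conc}. Also, $\|\sh\|_\infty\le4h_0$ and $\|\sh\|_1\le2h_0\ell m|\cD|$.

For a given block, the intervals $[j,j']$ of the defects of one kind have disjoint interiors. On $\cE$, it follows from~\eqref{eq:E} that
\[
\sum_{\cD}\bigl(n_{j'}(B)-n_j(B)\bigr)\le\frac{|\cD|}4+\frac{2C_1kT}{\ell m}.
\]
On the other hand, $\bar\sigma^j=-1$ on $B_j$ and $\bar\sigma^{j'}=+1$ on $B_{j'}$ for each defect. Therefore, on $\cE$,
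\begin{equation}\label{eq:Slarge}
S\ge2h_0\ell m\sum_{\cD}\bigl(1-\delta-n_{j'}(B)+n_j(B)\bigr)\ge h_0\ell m|\cD|-CT/w .
\end{equation}

To each piece $\gamma$ of $\Gamma_i$, associate the ball $V_\gamma$ of radius $K\|\gamma\|$ centred at its entry point. Outside these balls, $\sigma_{\Gamma_i}=\bar\sigma^i$, and $I_{\Gamma_i}$ lies at height $i-1$ or $i$. Summing either over cubes or over rows,
\[
\sum_v|\sh_v|\,e^{-\sqrt{d(v,V_\gamma)}}\le K\min\bigl(h_0\|\gamma\|^3,\|\gamma\|\bigr).
\]
There are at most $k(T+1)$ pieces. Applying Lemma~\ref{lem:conc} to each copy, we get
\begin{align*}
\log\mathbb E(e^S\,|\,\Gamma_1,\dots,\Gamma_k)&\le K(kh_0+\delta)\|\sh\|_1+K\Delta+KkTh_0w^{3/8}\\
&\le\tfrac12h_0\ell m|\cD|+K\Delta+CTw^{-5/8}.
\end{align*}
Since $h_0\ell\ge c/k$, the claim follows from~\eqref{eq:Slarge} and Markov's inequality.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:shape}}\label{sec:proof}

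We prove that, for $u=\rho(1,-s)$ and uniformly in $|s|\le5/4$,
\begin{equation}\label{eq:goal}
f(u)=f(0)+\rho\,\st(s)+\frac{\pi^2}6D(s)\rho^3+o(\rho^3).
\end{equation}
This identifies $\rho\,\st(s)$ as the directional derivative at $0$ of the convex function $f$, which has the symmetries of the lattice. The images of the sector $|s|\le5/4$ under these symmetries overlap. So $\ts$ is a norm, and $\partial\cF$ is analytic with positive curvature, by Proposition~\ref{prop:OZ}. Theorem~\ref{thm:main} then follows from~\eqref{eq:curv}.

By compactness, we may assume that $s$ converges as $\rho\to0$. We write $D$ for the limit of $D(s)$, and put $P=\pi^2D/3$.

\subsection{The Free Energy of a Bundle}

\begin{proposition}\label{prop:bundle}
Let $\epsilon'>0$. If $M$ is large and $\epsilon$ is small, then every bundle satisfies, for large $w$,
\[
\log\frac{\cZ_R(b)}{\cZ_R(0)}\le-kT\Bigl(\st(s)+\bigl(\tfrac P2-\epsilon'\bigr)\rho^2\Bigr).
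\]
\end{proposition}

\begin{proof}
We need to estimate the expectation in Proposition~\ref{prop:penalty} on the exponential scale $kT/w^2\asymp Tw^{-1/2}$.

The exponential tails of $\mathbf p$ give $\bQ^{\otimes k}[e^{c\Delta}]\le(CT)^k$. Hence $\{\Delta>Tw^{-1/4}\}$ has mass at most $e^{-cTw^{-1/4}}$. Outside this event, the penalty is at most $e^{-cTw^{-1/8}}$ as soon as $|\cD|>w^{-1/8}kT/m$. Both contributions are negligible. It remains to bound the mass of
\[
\mathcal G=\{\Delta\le Tw^{-1/4},\ |\cD|\le w^{-1/8}kT/m\}.
\]

Let $\psi$ be $1$ on $(-\infty,-6\epsilon]$, $0$ on $[-5\epsilon,\infty)$, and linear in between. For a large constant $\alpha$, define
\begin{equation}\label{eq:U}
\phi(r)=P\min(r_+,2M)+\alpha\psi(r),\qquad U(y_1,\dots,y_M)=\sum_{j<M}\phi(y_{j+1}-y_j).
\end{equation}
The first term of $\phi$ acts as a pressure. We claim that, on $\mathcal G$ and for large $w$,
\begin{equation}\label{eq:budget}
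\sum_{j<k\text{ confined}}\ \sum_{t<T}\phi\Bigl(\frac{Y_{j+1}(t)-Y_j(t)}w\Bigr)\le(1+9\epsilon)PkT .
\end{equation}
Indeed, $\phi$ is bounded and Lipschitz. Confined indices fail to be active in at most $K\Delta=o(kT/m)$ pairs (index, period). So, up to an error $o(kT)$, we may keep only the active indices and use the positions at the beginning of each period. A nonzero value of $\psi$ produces a defect of the first kind, so the $\psi$-terms contribute $o(kT)$. An active $j$ claims at least $\min((y_{j+1}-y_j)_+,2Mw)/\ell-4$ blocks. The total number of claims is at most $|\cD|$ plus the number of blocks, and there are at most $(1+4\epsilon)kwT/(\ell m)$ blocks. The pressure terms thus contribute at most $(1+8\epsilon+o(1))PkT$. This proves~\eqref{eq:budget}.

Split the steps into $k/M$ groups of $M$ consecutive ones. For a group with positions $\mathbf Y(t)\in\R^M$, let $H=w^{-2}\sum_{t<T}U(\mathbf Y(t)/w)$ if all its steps are confined, and $H=0$ otherwise. By~\eqref{eq:budget} and the independence of the groups,
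\[
\bQ^{\otimes k}(\mathcal G)\le e^{(1+9\epsilon)PkT/w^2}\prod_{\text{groups}}\bQ^{\otimes M}[e^{-H}].
\]
The variables $\zeta-s\theta$ are centred and have exponential tails. By Chernoff's bound, the steps that are not confined have mass at most $CTe^{-c(kw)^2/T}\le e^{-cw^{7/4}}$. This is negligible on the scale $T/w^2\asymp w^{5/4}$. Lemmas~\ref{lem:FK} and~\ref{lem:eigen} now give
\[
\limsup_{w\to\infty}\frac{w^2}{kT}\log\bQ^{\otimes k}(\mathcal G)\le(1+9\epsilon)P-\frac{\frac32P(M-2)-P(1+6\epsilon M)-1}{M}.
\]
The right-hand side tends to $-P/2$ as $M\to\infty$ and $\epsilon\to0$.
\end{proof}

\subsection{Lower Bound in~\eqref{eq:goal}}

Let $R_0=[0,T^3]\times[0,T]$ and $\vartheta\in[0,1]$. Add an integer to $\lfloor u\cdot y+\vartheta\rfloor$ so that its boundary values for $R_0$ lie in $[0,k']$, where $k'=\rho T^3+O(T)$ is a multiple of $k$. Let $b'$ be its truncation to $[0,k']$. Let $R$ be obtained by extending $R_0$ by $2T^2$ on the left and on the right.

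By Lemma~\ref{lem:volume}, $\cZ_{R_0}(b')\le e^{CT^3}\cZ_R(b')$. Sorting the boundary conditions $b',k,2k,\dots,k'-k$ produces $k'/k$ bundles, up to vertical translations. Lemma~\ref{lem:sort} with $F\equiv1$, Proposition~\ref{prop:bundle} and~\eqref{eq:flat} therefore yield
\[
\log\cZ_{R_0}(\lfloor u\cdot y+\vartheta\rfloor)\le-T^4\Bigl(f(0)+\rho\,\st(s)+\bigl(\tfrac P2-\epsilon'\bigr)\rho^3\Bigr)+CT^3 .
\]
Since $(\log T)/T=o(\rho^3)$, the lower bound follows from Proposition~\ref{prop:finite}.

\subsection{Upper Bound in~\eqref{eq:goal}}

Fix $M$, $\epsilon$, $A\ge1$ and a large $w$, and let $N=\lfloor Aw^2\rfloor$. In this subsection, $O(n)$ may depend on all of these. Consider~\eqref{eq:skel} for $R=[0,n]^2$ and $b=\lfloor u\cdot y\rfloor$. Group the level lines of $b$ by $M$, and place each group in the middle of a corridor of width $Mw$ and direction $(s,1)$.

In each corridor, take a longest interval of rows whose length is a multiple of $N$ and in which the corridor stays at distance at least $2$ from $\partial R$. In this interval, replace the $M$ level lines by concatenations of pieces which realize the event of Lemma~\ref{lem:corridor} in each successive group of $N$ rows. At the end, rejoin the level lines by bare runs.

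The resulting steps, with their clusters, are pairwise disjoint. So they form a skeleton whose weight is exactly the product of their weights. The bare parts have total length $O(n)$. The replaced parts have total duration $\rho n^2+O(n)$, and each of them has displacement $s$ times its duration, up to $O(w)$. By Proposition~\ref{prop:OZ} and Lemma~\ref{lem:corridor},
\[
\log\frac{\cZ_R(b)}{\cZ_R(0)}\ge-\rho n^2\st(s)+\frac{\rho n^2}{MN}\log\bigl(c_3e^{-AE_0}\bigr)-O(n).
\]
Let $n\to\infty$, then $w\to\infty$, then $A\to\infty$. This gives
\[
\limsup_{\rho\to0}\rho^{-3}\bigl(f(u)-f(0)-\rho\,\st(s)\bigr)\le E_0/M .
\]
The right-hand side tends to $\pi^2D/6$ as $\epsilon\to0$ and $M\to\infty$. This completes the proof of Theorem~\ref{thm:main}.\qed

\subsection{Proof of Corollary~\ref{cor:shape}}

Since $\ts$ is the directional derivative of $f$ at $0$, we have $z(y)=f(0)$ exactly when $y\in\cF$. Let $g(u)=f(u)-f(0)-\ts(u)$. By Theorem~\ref{thm:main} and convexity along rays, $g(u)\ge c\min(|u|^3,|u|)$. Moreover,
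\[
f(0)-z(y_0+r\mathbf e)=\sup_u\bigl\{r\,u\cdot\mathbf e-(\ts(u)-u\cdot y_0)-g(u)\bigr\}.
\]
The middle term $\ts(u)-u\cdot y_0$ vanishes when $u/|u|=\mathbf e$. It is at least $c|u|\,|u/|u|-\mathbf e|^2$ in general, since $\partial\cF$ is smooth and strictly convex. So only vectors with $|u|\le C\sqrt r$ and $|u/|u|-\mathbf e|\le C\sqrt r$ matter. The supremum is therefore asymptotic to
\[
\sup_{\rho\ge0}\Bigl(r\rho-\frac{\pi^2}6\chi(\mathbf e)\rho^3\Bigr)=\frac{2\sqrt2}{3\pi\sqrt{\chi(\mathbf e)}}\,r^{3/2}.\qquad\qed
\]

\section{Fluctuation Theory of the Effective Random Walks}\label{sec:rw}

For independent pieces with law $\mathbf p$, Donsker's theorem and the law of large numbers for the durations show that $(Y(w^2\,\cdot)-Y(0))/w$ converges to a Brownian motion with variance $D$. The exponential moments are uniform in $s$, so this also holds when $s$ varies with $w$ and converges.

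We shall use that the lowest Dirichlet eigenvalue of $-\frac D2\nabla^2$ in the simplex $\{0<z_1<\dots<z_n<a\}$ is
\begin{equation}\label{eq:fermi}
\frac{\pi^2D}{2a^2}\sum_{j=1}^nj^2\ \ge\ \frac{Pn^3}{2a^2}.
\end{equation}
Its eigenfunction is $\det(\sin(\pi iz_j/a))_{i,j\le n}$.

Let $U$ be given by~\eqref{eq:U}, and let $E(U)$ be the bottom of the spectrum of $-\frac D2\nabla^2+U$ on $L^2(\R^M)$.

\begin{lemma}\label{lem:FK}
Uniformly in the starting points,
\[
\limsup_{w\to\infty}\frac{w^2}T\log\bQ^{\otimes M}\Bigl[e^{-w^{-2}\sum_{t<T}U(\mathbf Y(t)/w)}\Bigr]\le-E(U).
\]
\end{lemma}

\begin{proof}
Fix $0<E'<E(U)$ and $\epsilon_1>0$. Let $\mathbf B$ be the Brownian motion in $\R^M$ with variance $D$, started at an arbitrary point. Split according to whether $\mathbf B_A$ lies within distance $A^2$ of $\mathbf B_0$. The Markov property at time $1$ and the Cauchy--Schwarz inequality give
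\[
\bE e^{-\int_0^AU(\mathbf B_r)dr}\le CA^Me^{-E(U)(A-1)}+Ce^{-cA^3}.
\]
Choose $A$ so that this is at most $\frac12e^{-E'A}$.

Last pieces of duration more than $\epsilon_1T$ have mass at most $Ce^{-c\epsilon_1T}$. Since $U\ge0$, we may keep only the rows $t<(1-\epsilon_1)T$. We may then replace $\bQ$, up to a constant factor, by the law of a first piece followed by an infinite sequence of independent pieces.

Split these rows into $n$ intervals of length $\lfloor Aw^2\rfloor$. Call an interval bad if, in one of the $M$ walks, the piece containing its first line has size more than $\sqrt w$. Condition on all pieces that start no later than the first line of an interval that is not bad. Since $U$ is bounded and Lipschitz, Donsker's theorem shows that the factor coming from this interval has conditional expectation at most $e^{-E'A}$, for large $w$ and uniformly in the past. By iteration, the trajectories with at most $\epsilon_1n$ bad intervals contribute at most $e^{-E'A(1-\epsilon_1)n}$.

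A piece of size $\|\gamma\|>\sqrt w$ makes at most $2\|\gamma\|/\sqrt w$ intervals bad. By the exponential tails, more than $\epsilon_1n$ intervals are bad with probability at most $Ce^{-c\epsilon_1n\sqrt w}$, which is negligible. Now let $\epsilon_1\to0$ and $E'\to E(U)$.
\end{proof}

\begin{lemma}\label{lem:eigen}
If $\alpha$ is large enough, then $E(U)\ge\frac32P(M-2)-P(1+6\epsilon M)-1$.
\end{lemma}

\begin{proof}
Drop the kinetic energy of $y_1$ and $y_M$, and regard them as parameters. With $r=y_M-y_1$,
\[
U\ge P\min(r_+,2M)+\alpha\one_{\{(y_2,\dots,y_{M-1})\notin O_r\}},
\]
where $O_r$ is defined by $y_j-y_{j+1}<6\epsilon$ for all $j<M$. The set $O_r$ is empty or is a translate of the simplex in~\eqref{eq:fermi}, with $n=M-2$ and $a=r+6\epsilon(M-1)$.

Let $e_\alpha(r)$ be the bottom of the spectrum of $-\frac D2\nabla^2+\alpha\one_{O_r^c}$ on $\R^{M-2}$. It is nonincreasing in $r$, and tends to the Dirichlet eigenvalue of $O_r$ as $\alpha\to\infty$. So we can choose $\alpha$ such that
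\[
e_\alpha(i)\ge\frac{P(M-2)^3}{2(i+6\epsilon M)^2}-1,\qquad i=1,\dots,2M .
\]
If $r>2M$, the energy is at least $2PM$. Otherwise, it is at least $P(i-1)+e_\alpha(i)$ with $i=\max(1,\lceil r\rceil)$. We conclude with the inequality $a+(M-2)^3/(2a^2)\ge\frac32(M-2)$, applied to $a=i+6\epsilon M$.
\end{proof}

Finally, let
\[
O=\{y\in\R^M:\ y_1>\epsilon,\ y_{j+1}>y_j+\epsilon\text{ for }j<M,\ y_M<M-\epsilon\}.
\]
Let $G\subset O$ be the closed cube of side $1/5$ centred at $(\frac12,\frac32,\dots,M-\frac12)$. Let $E_0$ be the Dirichlet eigenvalue of $O$. It is given by the left-hand side of~\eqref{eq:fermi} with $n=M$ and $a=M-(M+1)\epsilon$.

\begin{lemma}\label{lem:corridor}
There exists $c_3>0$, independent of $A\ge1$, such that the following holds for large $w$ and $N=\lfloor Aw^2\rfloor$. Start $M$ independent walks with pieces of law $\mathbf p$ from $\mathbf Y(0)\in wG$. With probability at least $c_3e^{-AE_0}$, all pieces up to time $N$ have size at most $\sqrt w$, $\mathbf Y(t)\in wO$ for $t\le N$, each walk starts a new piece at time $N$, and $\mathbf Y(N)\in wG$.
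\end{lemma}

\begin{proof}
By the eigenfunction expansion, a Brownian motion started in $G$ stays in $O$ until time $A$ and ends in the interior of the concentric cube of side $1/10$ with probability at least $ce^{-AE_0}$. By Donsker's theorem, the walks do the same until time $N-\lceil 2\sqrt w\rceil$, with at least half this probability. The probability of a piece of size more than $\sqrt w$ tends to $0$, and so does the probability of a displacement more than $w^{3/4}$ in the remaining rows. Lastly, $\mathbf p(\theta=1)>0$. By the renewal theorem, each walk then starts a new piece at time $N$ with conditional probability bounded from below.
\end{proof}

\appendix

\section{A Finite-Size Estimate}\label{app}

Subadditivity bounds $f$ from above by finite-volume free energies. Here we prove a quantitative bound in the opposite direction. The first lemma is the classical monotonicity behind subadditivity; see~\cite{MMR}.

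\begin{lemma}\label{lem:volume}
Let $\Lambda\subset\Lambda'$. Let $N$ be the number of plaquettes that separate opposite spins of $\xi$ and border $\Lambda'$ but not $\Lambda$. Then
\[
\frac{Z_\Lambda(\xi)}{Z_\Lambda(+)}\le e^{\beta N}\,\frac{Z_{\Lambda'}(\xi)}{Z_{\Lambda'}(+)} .
\]
\end{lemma}

\begin{proof}
The claim is equivalent to $\mu^\xi_{\Lambda'}(\sigma=\xi\text{ on }\Lambda'\setminus\Lambda)\le\mu^+_{\Lambda'}(\sigma=+\text{ on }\Lambda'\setminus\Lambda)$. Expand the indicators in products of spins $\sigma_A$, and use the Griffiths inequality $|\mu^\xi_{\Lambda'}(\sigma_A)|\le\mu^+_{\Lambda'}(\sigma_A)$.
\end{proof}

Let $h_\xi(y)$ be the height obtained by moving all $+$ spins of $\xi$ to the bottom of the column $y$. The next lemma is an uncrossing argument, of the kind familiar for submodular functions~\cite{Lov}.

\begin{lemma}\label{lem:uncross}
Let $\xi_1,\dots,\xi_N$ be boundary conditions, and let $\bar h=\frac1N\sum_ih_{\xi_i}$. Then
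\[
\frac1N\sum_i\log\cZ_R(\xi_i)\le\max_{\vartheta\in[0,1]}\log\cZ_R(\lfloor\bar h+\vartheta\rfloor).
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:sort}, with $F\equiv1$, to the $NJ$ boundary conditions obtained by shifting each $\xi_i$ upward by $1,\dots,J$. For $j$ at distance more than a constant from both ends of $[0,J]$, the number of $+$ spins in layer $j$ of a boundary column $y$ is $N(\bar h(y)+J+1-j)$. So all sorted boundary conditions are of the form $\lfloor\bar h+\vartheta\rfloor$ with $\vartheta\in\R$, except for a bounded number of them. Up to vertical translation, the exceptions do not depend on $J$ when $J$ is large. Since $\cZ_R$ is invariant under vertical translations, it suffices to take logarithms, divide by $NJ$ and let $J\to\infty$.
\end{proof}

\begin{proposition}\label{prop:finite}
Let $|u|\le1$, $L\ge T\ge2$ and $R=[0,L]\times[0,T]$. Then
\[
f(u)\ge-\frac1{LT}\max_{\vartheta\in[0,1]}\log\cZ_R(\lfloor u\cdot y+\vartheta\rfloor)-C\,\frac{\log T}T .
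\]
\end{proposition}

\begin{proof}
Denote the maximum by $\Psi_0$, and note that $|\Psi_0|\le CLT$. Let $V=[0,n]^2$ and $b=\lfloor u\cdot y\rfloor$. Below, $O(n)$ may depend on $R$. By the Peierls estimate, the interfaces with $|I|\le C_2n^2$ carry at least half of the sum~\eqref{eq:int} for $\cZ_V(b)$. We keep only these, and extend $\sigma_I$ by $b$ outside $V$.

Tile the plane by translates $Q$ of $R$, separated by a grid that is one column thick. There are $(L+1)(T+1)$ positions of the grid. We retain the cells $Q$ whose lower left corner is within $\ell^\infty$-distance $3L$ of $V$. The \emph{trace} $\omega$ of $I$ is the set of its plaquettes that touch a column of the grid. It determines the boundary condition $\xi_Q$ that $\sigma_I$ induces on each cell.

\smallskip\noindent\emph{Interfaces with a given trace.} By the FKG inequality, conditioning the grid to be $+$ can only increase the probability in~\eqref{eq:int}. Thus the weight of $I$ is at most
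\[
\prod_Qe^{-\beta|I_Q|}\,\mu^+_{Q\cap V}(\sigma'=+\text{ on the cubes touching }I),
\]
where $I_Q$ is the part of $I$ in the closed cylinder over $Q\cap V$.

The factor of $Q$ is the normalized weight of the configurations in $Q\cap V$ that agree with $\sigma_I$ on the boundary and on the cubes touching $I$. From any such configuration one recovers $I_Q$: it is the union of the components of $\partial\sigma$ that touch $\omega$ or the boundary curve of $V$. So, for a given $\omega$, different $I_Q$ correspond to disjoint sets of configurations, and the sum over $I_Q$ is at most $\cZ_{Q\cap V}(\xi_Q)$. Using Lemma~\ref{lem:volume} for the cells not contained in $V$, we find that the interfaces with trace $\omega$ have total weight at most
\begin{equation}\label{eq:trace}
e^{\beta|\omega|+O(n)}\prod_Q\cZ_Q(\xi_Q).
\end{equation}

\smallskip\noindent\emph{Counting traces.} List the plaquettes of $\omega$ in their order of appearance along a walk of length at most $2|I|$ that visits all of $I$, starting at a fixed point of the boundary curve. The successive displacements have total length at most $Cn^2$. Weighting each displacement by $e^{-\text{length}/T}$ shows that at most $e^{Cn^2/T}(KT)^{3i}$ traces have $i$ plaquettes. Therefore, for a suitable $C_3$ and each position of the grid,
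\begin{equation}\label{eq:count}
\sum_\omega e^{\beta|\omega|-C_3|\omega|\log T}\le e^{Cn^2/T}.
\end{equation}

\smallskip\noindent\emph{Choosing the grid.} Fix $I$ and average over the positions of the grid. The average of $|\omega|$ is at most $Cn^2/T$. As the grid moves, the corner of $Q$ visits once each lattice point of a square containing $V$. Apply Lemma~\ref{lem:uncross} to all these $\xi_Q$, translated back to $R$. The increments of $\bar h$ are averages of increments of $h_{\sigma_I}$ over a square, on whose boundary $h_{\sigma_I}=b$. They telescope, so that $\bar h(y)=u\cdot y+\text{const}+o(1)$ as $n\to\infty$, uniformly in $I$. Changing the boundary heights by at most $1$ changes $\log\cZ_R$ by at most $CL$. It follows that, for every $I$, some position of the grid satisfies
\[
\sum_Q\log\cZ_Q(\xi_Q)+C_3|\omega|\log T\le\frac{n^2\,\Psi_0}{(L+1)(T+1)}+Cn^2\,\frac{\log T}T+O(n).
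\]

Now sum~\eqref{eq:trace} over the positions of the grid and over the traces that satisfy this inequality. By~\eqref{eq:count},
\[
\log\cZ_V(b)\le\frac{n^2\,\Psi_0}{LT}+Cn^2\,\frac{\log T}T+O(n).
\]
Dividing by $n^2$ and letting $n\to\infty$ proves the proposition.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAY} Y. Akutsu, N. Akutsu and T. Yamamoto. Universal jump of Gaussian curvature at the facet edge of a crystal. \emph{Phys. Rev. Lett.} 61:424--427, 1988.

\bibitem{vdB} J. van den Berg. A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet. \emph{Comm. Math. Phys.} 152:161--166, 1993.

\bibitem{BEF} J. Bricmont, A. El Mellouki and J. Fr\"ohlich. Random surfaces in statistical mechanics: roughening, rounding, wetting,\dots\ \emph{J. Stat. Phys.} 42:743--798, 1986.

\bibitem{CMT} P. Caputo, F. Martinelli and F. L. Toninelli. On the probability of staying above a wall for the $(2+1)$-dimensional SOS model at low temperature. \emph{Probab. Theory Related Fields} 163:803--831, 2015.

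\bibitem{CK} R. Cerf and R. Kenyon. The low-temperature expansion of the Wulff crystal in the 3D Ising model. \emph{Comm. Math. Phys.} 222:147--179, 2001.

\bibitem{Dob} R. L. Dobrushin. Gibbs state describing coexistence of phases for a three-dimensional Ising model. \emph{Theory Probab. Appl.} 17:582--600, 1972.

\bibitem{FS} P. L. Ferrari and H. Spohn. Step fluctuations for a faceted crystal. \emph{J. Stat. Phys.} 113:1--46, 2003.

\bibitem{GMRT} A. Giuliani, V. Mastropietro, B. Renzi and F. Toninelli. Rough-to-frozen transition in non-integrable dimer models. arXiv:2611.05516, 2026.

\bibitem{GM} E. E. Gruber and W. W. Mullins. On the theory of anisotropy of crystalline surface tension. \emph{J. Phys. Chem. Solids} 28:875--887, 1967.

\bibitem{HKZ} P. Holick\'y, R. Koteck\'y and M. Zahradn\'ik. Rigid interfaces for lattice models at low temperatures. \emph{J. Stat. Phys.} 50:755--812, 1988.

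\bibitem{IOVW} D. Ioffe, S. Ott, Y. Velenik and V. Wachtel. Invariance principle for a Potts interface along a wall. arXiv:2001.04737, 2020.

\bibitem{IST} D. Ioffe, S. Shlosman and F. L. Toninelli. Interaction versus entropic repulsion for low temperature Ising polymers. \emph{J. Stat. Phys.} 158:1007--1050, 2015.

\bibitem{JST} C. Jayaprakash, W. F. Saam and S. Teitel. Roughening and facet formation in crystals. \emph{Phys. Rev. Lett.} 50:2017--2020, 1983.

\bibitem{KOS} R. Kenyon, A. Okounkov and S. Sheffield. Dimers and amoebae. \emph{Ann. of Math.} 163:1019--1056, 2006.

\bibitem{KP} R. Koteck\'y and D. Preiss. Cluster expansion for abstract polymer models. \emph{Comm. Math. Phys.} 103:491--498, 1986.

\bibitem{LL} B. Laslier and E. Lubetzky. GFF for 3D Ising interfaces in three moves of Tetris. arXiv:2611.16943, 2026.

\bibitem{Leb} J. L. Lebowitz. GHS and other inequalities. \emph{Comm. Math. Phys.} 35:87--92, 1974.

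\bibitem{Lov} L. Lov\'asz. Submodular functions and convexity. In \emph{Mathematical Programming: The State of the Art}, pages 235--257. Springer, 1983.

\bibitem{MMR} A. Messager, S. Miracle-Sol\'e and J. Ruiz. Convexity properties of the surface tension and equilibrium crystals. \emph{J. Stat. Phys.} 67:449--470, 1992.

\bibitem{MS} S. Miracle-Sol\'e. Surface tension, step free energy, and facets in the equilibrium crystal. \emph{J. Stat. Phys.} 79:183--214, 1995.

\bibitem{PT} V. L. Pokrovsky and A. L. Talapov. Ground state, spectrum, and phase diagram of two-dimensional incommensurate crystals. \emph{Phys. Rev. Lett.} 42:65--67, 1979.

\end{thebibliography}

\end{document}
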